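\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\im}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
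\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Diffusion between finite-gap tori]{Diffusion between finite-gap tori and arbitrarily fast growth of Sobolev norms for the 2D cubic NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation on the square two-dimensional torus near the invariant tori of the integrable 1D equation. Guardia, Hani, Haus, Maspero and Procesi showed that, close in $L^2$ to a small Diophantine finite-gap torus, the $H^s$ norm can be multiplied by $K$ within a time $e^{K^\sigma}$. Their solutions stay $L^2$-close to the torus meanwhile. We prove that one can leave the torus and reach any other one of the same mass: given two functions of one variable with equal $L^2$ norms, some smooth solution passes arbitrarily close to both in $L^2$. In particular, every nonzero finite-gap torus is unstable in $L^2$. We also prove that, for $s>0$ and $s\neq1$, the $H^s$ norm can grow by any factor in any prescribed positive time, arbitrarily close in $L^2$ to any smooth solution. No smallness or non-resonance condition is imposed.
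\end{abstract}

\maketitle

\section{Introduction}

The actions of an integrable Hamiltonian system never change. Since the work of Arnold \cite{Arnold}, one expects that a weak coupling to further degrees of freedom lets them drift over distances which do not shrink with the coupling. The cubic NLS equation on the two-dimensional torus contains an integrable system, made of the solutions that depend on one variable, and the remaining Fourier modes supply such a coupling. In this paper we show that an arbitrarily small mass placed in those modes can steer the integrable part between any two states of equal mass.

\medskip
\noindent{\bf 1.1. The equation and its one-dimensional tori.}
We consider
\begin{equation}\label{NLS}\tag{2D-NLS}
\im\partial_tu+\Delta u=|u|^2u,\qquad (x,y)\in\T^2=\R^2/(2\pi\Z)^2 .
\end{equation}
Smooth data give global smooth solutions \cite{Bourgain93}, which conserve the mass $\|u\|_{L^2}^2$, the momentum and the energy. We regard $L^2(\T)$ as the subspace of $L^2(\T^2)$ of functions independent of $y$. On it the equation becomes
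\begin{equation}\label{NLS1}\tag{1D-NLS}
\im\partial_tq+\partial_x^2q=|q|^2q ,
\end{equation}
which has global Birkhoff coordinates \cite{GK}. Every solution of \eqref{NLS1} moves on a compact invariant torus, and the tori of finite dimension are called \emph{finite-gap tori}. The simplest ones are the orbits of plane waves. All these tori are Lyapunov stable in $L^2(\T)$ for \eqref{NLS1}.

\medskip
\noindent{\bf 1.2. Sobolev norm growth and instability.}
Bourgain \cite{Bourgain00} asked whether Sobolev norms of solutions of \eqref{NLS} can be unbounded. Arbitrarily large finite growth was obtained near zero in \cite{CKSTT}, with time estimates in \cite{GuardiaK}, and near plane waves in \cite{Hani}. Guardia, Hani, Haus, Maspero and Procesi \cite[Theorem 1.1]{GHHMP}, using the reducibility theory of \cite{MP}, treated small finite-gap tori $\cT$ with generic support and actions in a Cantor set. They proved two statements.
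\begin{itemize}
\item[(a)] For $0<s<1$, there are solutions starting $\delta$-close to $\cT$ in $H^s$ whose $H^s$ norm reaches $K$.
\item[(b)] For $s>1$, there are solutions starting $K^{-\sigma'}$-close to $\cT$ in $L^2$ such that $\|u(T)\|_{H^s}\geq K\|u(0)\|_{H^s}$ for some $T\leq e^{K^\sigma}$.
\end{itemize}
Recently Chen \cite{Chen1} answered Bourgain's question for every $s>1$. In \cite{Chen2} he announced smooth solutions which start arbitrarily close to any small one-dimensional datum and attain the optimal rate $t^{s-1+o(1)}$ along a sequence of times.

In these constructions the growth is carried by a very small amount of mass, and the bulk of the solution stays near the torus where it started. They leave open whether the tori are stable in $L^2$, that is, whether the actions of \eqref{NLS1} can change by a fixed amount under an arbitrarily small perturbation. They also need times which tend to infinity with the growth factor.

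\medskip
\noindent{\bf 1.3. Statement of results.}

\begin{theorem}\label{thm:main}
Let $\delta>0$.
\begin{enumerate}
\item Let $\phi_0,\phi_1\in L^2(\T)$ have the same mass. There are a smooth solution $u$ of \eqref{NLS} and a time $T>0$ such that
\[
\|u(0)-\phi_0\|_{L^2(\T^2)}<\delta,\qquad \|u(T)-\phi_1\|_{L^2(\T^2)}<\delta,
\]
and $u(t)$ stays within distance $\delta$ of the subspace $L^2(\T)$ for $0\leq t\leq T$.
\item Let $u_*$ be any smooth solution of \eqref{NLS}. Let $s>0$, $s\neq1$, $K>0$ and $0<T_0\leq T$. There is a smooth solution $u\neq0$ of \eqref{NLS} such that
\[
\sup_{0\leq t\leq T}\|u(t)-u_*(t)\|_{L^2(\T^2)}<\delta,\qquad \|u(T_0)\|_{H^s(\T^2)}\geq K\|u(0)\|_{H^s(\T^2)} .
\]
\end{enumerate}
\end{theorem}

Applying the second statement to the solution given by the first, we obtain the following.

\begin{corollary}\label{cor}
Let $\cT_0,\cT_1$ be any two finite-gap tori of the same mass. Let $s>0$, $s\ne1$, and $\delta,K,T_0>0$. There is a smooth solution of \eqref{NLS} which starts $\delta$-close to $\cT_0$ in $L^2$, multiplies its $H^s$ norm by at least $K$ within time $T_0$, and comes $\delta$-close to $\cT_1$ in $L^2$. In particular, no finite-gap torus other than $\{0\}$ is Lyapunov stable in $L^2(\T^2)$.
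\end{corollary}

\noindent{\bf 1.4. Comments and remarks on Theorem \ref{thm:main}.}
\begin{enumerate}
\item The first statement settles the endpoint $s=0$ of the instability in (a). The $L^2$ norm cannot grow, and the theorem says that its conservation is the only obstruction to moving between one-dimensional states. Taking for $\phi_1$ a plane wave of high frequency, we see that all but an arbitrarily small part of the mass can be sent to frequencies as high as we wish.

\item The second statement contains (b). It removes all the hypotheses on the torus, allows two-dimensional solutions $u_*$ and exponents $0<s<1$, and replaces $e^{K^\sigma}$ by an arbitrary positive time. Thus no estimate $\|u(t)\|_{H^s}\leq C(t,\|u(0)\|_{L^2})\|u(0)\|_{H^s}$ with a locally bounded function $C$ holds on $\T^2$, even for small mass and short time.

\item \emph{Why $L^2$?} The second statement is false if $L^2$ is replaced by $H^\sigma$ with $\sigma>0$, by the local theory of \cite{Bourgain93}. The first is false in $H^\sigma$ with $\sigma\geq1/2$, where the momentum is continuous. We do not know whether it holds for some $0<\sigma<1/2$. Our perturbations are large in these spaces, so the theorem does not contain (a).

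\item We give no estimate of the time in the first statement. We also do not prove it for general $\phi_0,\phi_1\in L^2(\T^2)$, which would be the natural full statement. Our proof needs the flow being steered to be recurrent, with derivatives that grow at most polynomially.
\end{enumerate}

\noindent{\bf 1.5. Scheme of the proof.}
\begin{enumerate}
\item In Section \ref{sec:notation} we show that one can go approximately from $\phi_0$ to $\phi_1$ by alternating the 1D flow with finitely many rotations of single Fourier coefficients.

\item In Section \ref{sec:toy} we attach to each rotation a finite set of very high frequencies, called a \emph{cell}. The resulting toy model couples \eqref{NLS1} to pendula and rotators. The coupling is weak because each pendulum is spread over many lattice points of two circles. Each cell also contains a nearly rectangular parallelogram, which stores a large energy in a small mass. The use of rectangles goes back to \cite{CKSTT}, and rectangles with one vertex on a one-dimensional solution are central in \cite{Chen1}. Melnikov theory was applied to coupled resonant rectangles in \cite{GGMP}.

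\item In Sections \ref{sec:manifolds} and \ref{sec:drift} we run Arnold's mechanism. We use the scattering map \cite{DLS} together with recurrence of the inner dynamics, as in \cite{GT,GLS}. Each swing of a pendulum gives a small kick to the 1D solution. We show that the kicks generate the required rotation, by arguments from geometric control theory (compare \cite{Sarychev}, where the control is an external force).

\item Section \ref{sec:fast} concerns the second statement. A wave spread over $B^2$ modes has resonant interactions enhanced by a factor $\log B$. This effect is known from \cite{Bourgain93,Kishimoto,HK}, and it leads to the continuous resonant equation of \cite{FGH,GHT}. Using two cosets of a sublattice, we obtain two weakly coupled copies of that equation. In them two Gaussians exchange their energy according to an explicit law. Growth through the interaction of two bubbles appears, for another equation, in \cite{GLPR}.

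\item In Section \ref{sec:approx} we send the high frequencies to infinity and return to \eqref{NLS}.
\end{enumerate}

\section{Notation and functional setting}\label{sec:notation}

\subsection{Notation}
Tori carry the normalized measure, and $\hat q(k)$ denotes a Fourier coefficient. We identify $\R^2$ with $\C$, so that $\Z^2=\Z[\im]$ and $k\cdot l=\Re(k\bar l)$. We write $\la t\ra=(1+|t|^2)^{1/2}$. Derivatives and linear spans are taken over $\R$.

We denote by $S^t$ the flow on $H^1(\T)$ of
\[
\im\partial_tq=-\partial_x^2q+|q|^2q-2\|q\|_{L^2}^2q .
\]
It differs from the flow of \eqref{NLS1} by a phase. Its Hamiltonian is
\[
H_1(q)=\|\partial_xq\|_{L^2}^2+\tfrac12\|q\|_{L^4}^4-\|q\|_{L^2}^4 .
\]

\subsection{The Birkhoff map}
This is the only consequence of integrability that we use.

\begin{theorem}[\cite{GK}]\label{thm:GK}
There is a real analytic diffeomorphism $q\mapsto(\fz_k)_{k\in\Z}$ from $H^1(\T)$ onto $h^1=\{\fz:\sum\la k\ra^2|\fz_k|^2<\infty\}$ which conjugates $S^t$ to $\fz_k\mapsto e^{-\im t\omega_k}\fz_k$. Each $\omega_k$ is a real analytic function on $h^1$ which depends only on the moduli $(|\fz_l|)_l$.
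\end{theorem}

The sets where all the moduli are fixed are compact invariant tori. In Birkhoff coordinates the flow preserves the distance to each of them, and in a small neighborhood of each
\begin{equation}\label{poly}
\|D^jS^t\|\leq C_j\la t\ra^j,\qquad j\geq1,\ t\in\R .
\end{equation}
Indeed, \eqref{poly} holds for $0\leq t\leq1$ by the local theory in the algebra $H^1(\T)$ and by compactness. After multiplying the $k$-th component by $e^{\im t\omega_k}$, the derivative $D^jS^t$ is a polynomial in $t$ of degree at most $j$. This gives \eqref{poly} for all $t$.

\subsection{Tangent vector fields}
Let $\cF$ be a relatively closed subset of an open set in a Hilbert space. A vector $Y$ is \emph{admissible} at $X\in\cF$ if $\dist(X+hY,\cF)=o(h)$ as $h\to0$ from both sides. A smooth vector field is \emph{tangent} to $\cF$ if its value at every point of $\cF$ is admissible. By \cite{Brezis,Martin}, a smooth field is tangent to $\cF$ if and only if its local flow preserves $\cF$.

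Composing flows shows that linear combinations of tangent fields are tangent. Since the admissible vectors at a point form a closed set, we get:
\begin{itemize}
\item[(T)] If the value of a smooth field at each $X\in\cF$ lies in the closed span of the values at $X$ of tangent fields, then its flow preserves $\cF$.
\end{itemize}

Let $\cR_{p,\alpha}$ be the map which multiplies $\hat q(p)$ by $e^{\im\alpha}$ and fixes the other coefficients.

\begin{proposition}\label{prop:word}
Let $\phi_0,\phi_1\in L^2(\T)$ have the same mass and let $\eps>0$. There are a trigonometric polynomial $q_0$ and maps $G_j=\cR_{p_j,\alpha_j}S^{t_j}$, $1\leq j\leq m$, with $t_j\in\R$, such that
\[
\|q_0-\phi_0\|_{L^2}<\eps,\qquad\|G_m\cdots G_1q_0-\phi_1\|_{L^2}<\eps .
\]
\end{proposition}

\begin{proof}
Approximate $\phi_0,\phi_1$ by trigonometric polynomials of equal mass. For $R$ large, we make their momenta $\sum k|\hat q(k)|^2$ equal by adding the same mass $O(1/R)$ at frequency $R$ to one of them and at frequency $-R$ to the other. Then we increase all the numbers $|\hat q(k)|^2$, $|k|\leq R$, by the same tiny amount. We obtain $q_0,q_1$, which are $\eps$-close to $\phi_0,\phi_1$. They lie in the manifold $\mathcal N$ of polynomials with Fourier support exactly $[-R,R]\cap\Z$ and with given mass and momentum. This manifold is the product of a convex set and a torus, so it is connected.

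Let $\cF$ be the $H^1$ closure of the orbit of $q_0$ under the group generated by all the $S^t$ and $\cR_{p,\alpha}$. It suffices to show that $q_1\in\cF$. The set $\cF$ is invariant under every multiplier $(e^{\im\alpha_k})_{k\in\Z}$, and in particular under $e^{-\im t\partial_x^2}$. If $Y$ is the Hamiltonian field of the quartic part of $H_1$, then
\[
e^{-\im t\partial_x^2}S^tq=q+tY(q)+o(t).
\]
So $Y$ is tangent to $\cF$, and so are its conjugates by multipliers. Integrate these conjugates over $\alpha\in\T^\Z$ against $\cos(\alpha_{k-1}-2\alpha_k+\alpha_{k+1}+\vartheta)$. By (T), the Hamiltonian flow of
\[
\Re\big(e^{\im\vartheta}\,\hat q(k-1)\,\ol{\hat q(k)}^{\,2}\,\hat q(k+1)\big)
\]
preserves $\cF$ for all $k$ and $\vartheta$. It moves the three squared moduli involved in the direction $(1,-2,1)$. For $|k|<R$ these directions span all the variations that keep the mass and the momentum. Together with the rotations, these fields therefore span the tangent space of $\mathcal N$ at each point. Thus $\cF\cap\mathcal N$ is open and closed in $\mathcal N$, and $q_1\in\cF$.
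\end{proof}

\section{Construction of the toy model}\label{sec:toy}

\subsection{Reduced systems}
Our frequencies will be polynomials in finitely many real variables, with coefficients in $\Z[\im]$ and of degree at most one in each variable. In Section \ref{sec:approx} the variables will be replaced by large integers. A triple $(\xi_1,\xi_2,\xi_3)$ of such polynomials is \emph{slow} if
\[
\Omega=2(\xi_1-\xi_2)\cdot(\xi_3-\xi_2)
\]
is a constant polynomial. It is \emph{trivial} if $\xi_2\in\{\xi_1,\xi_3\}$. A set $\Lambda$ is \emph{complete} if it contains $\xi_1-\xi_2+\xi_3$ for each of its slow triples. Its \emph{reduced system} is
\begin{equation}\label{reduced}
\im\dot a_\xi=-|a_\xi|^2a_\xi+\sum e^{\im\Omega t}a_{\xi_1}\bar a_{\xi_2}a_{\xi_3},\qquad\xi\in\Lambda,
\end{equation}
where the sum is over the nontrivial slow triples with $\xi_1-\xi_2+\xi_3=\xi$. It conserves $\sum|a_\xi|^2$.

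Some of the real variables are grouped into complex variables $\zeta_j$. Each frequency will have the form $\xi=\xi^c+\xi'$, where $\xi^c$ is a complex linear form in the $\zeta_j$, called the \emph{center} of $\xi$, and $\xi'$ does not depend on the $\zeta_j$.

\begin{lemma}\label{lem:centers}
In a nontrivial slow triple, either the three centers coincide, or they are distinct and $\xi_3-\xi_2=\im\lambda(\xi_1-\xi_2)$ for a real constant $\lambda\neq0$.
\end{lemma}

\begin{proof}
Put $k=\xi_1-\xi_2$ and $l=\xi_3-\xi_2$, and suppose for instance that $k^c\neq0$. The terms of $k\cdot l$ quadratic in $\zeta$ vanish, so the meromorphic function $l^c/k^c$ takes imaginary values. Hence it is a constant $\im\lambda$. The terms linear in $\zeta$ are then $\Re\big(k^c(\bar l'+\im\lambda\bar k')\big)$, and they vanish only if $l'=\im\lambda k'$. So $l=\im\lambda k$, and $\lambda\neq0$ because $l\neq0$.
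\end{proof}

\subsection{The set $\Lambda$}
Fix integers $n\geq1$ and $J\geq3$. Choose $J+2$ distinct pairs $\pm\eta$ of Gaussian integers of the same modulus, which is possible on a circle $|\eta|^2=5^k$ with $k$ large. Call two of the pairs $\pm\eta_1^*$ and $\pm\eta_2^*$, and let $U$ be the union of the other $J$ pairs.

Given $p\in\Z$, a complex variable $\zeta$ and real variables $\rho,\sigma,\sigma'$, define
\begin{align*}
A_1(\eta)&=p+(1+2\im)\zeta+\rho\eta, & B(\eta)&=p+(-3+4\im)\zeta+(1+2\im)\rho\eta,\\
A_2(\eta)&=p+(-4+2\im)\zeta+2\im\rho\eta, & C(\eta)&=p-3\zeta+(1-2\im)\rho\eta,
\end{align*}
and
\[
R=p+4\im\zeta,\qquad k_*=1+\im\sigma,\qquad l_*=n-\sigma\sigma'+\im\sigma' .
\]
Note that $k_*\cdot l_*=n$. The \emph{cell} attached to $p$ consists of the four circles
\[
A_1(U\cup\{\pm\eta_1^*\}),\qquad A_2(U\cup\{\pm\eta_2^*\}),\qquad B(U),\qquad C(U),
\]
and of the parallelogram $\{R,\,R+k_*,\,R+k_*+l_*,\,R+l_*\}$.

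Let $\Lambda$ be the union of the real integers $\Z$, of $m$ cells attached to $p_1,\dots,p_m$, each with its own variables, and of one further complex variable $\zeta_0$.

\begin{proposition}\label{prop:Lambda}
The set $\Lambda$ is complete. Its nontrivial slow triples are those in $\Z$ and those formed by three consecutive vertices of one of the following figures in a cell:
\begin{enumerate}
\item the parallelogram;
\item a rectangle formed by two diameters of one of the circles;
\item the rectangle with diagonals $\{p,B(\eta)\}$ and $\{A_1(\eta),A_2(\eta)\}$, for $\eta\in U$;
\item the rectangle with diagonals $\{R,C(\eta)\}$ and $\{A_1(\eta),A_2(-\eta)\}$, for $\eta\in U$.
\end{enumerate}
\end{proposition}

\begin{proof}
The figures in (3) and (4) are rectangles, since their diagonals have the same midpoint and
\[
A_2(\eta)-p=2\im(A_1(\eta)-p),\qquad A_2(-\eta)-R=-2\im(A_1(\eta)-R).
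\]
The nontrivial slow triples with a common center are those in $\Z$ and those in (1) and (2). Here we use Thales' theorem and the fact that $|k_*|^2$, $|l_*|^2$ and $|k_*\pm l_*|^2$ are not constant.

Consider a slow triple with distinct centers. In the linear relation of Lemma \ref{lem:centers} all three frequencies have nonzero coefficients. So a variable $\zeta_j$ which appears in one center appears in at least two, and the triple lies in the union of $\Z$ and one cell. The possible centers are then $\zeta$ times
\[
0,\ -3+4\im;\qquad 1+2\im,\ -4+2\im;\qquad 4\im,\ -3 .
\]
These are three diameters of one circle. Our centers form a right triangle, so they include one of these diameters. By the same relation, the coefficient of $\rho$ in the three frequencies is a complex affine function of the coefficient of $\zeta$. The same is true of their value at $\rho=\zeta=0$.

If the centers $0$ and $4\im\zeta$ both occurred, the coefficient of $\rho$ would vanish at two points and hence at the third. This is impossible, so at least two of the frequencies lie on circles. These equal $p$ at $\rho=\zeta=0$, and then so does the third. Therefore the third frequency is $p$, or $R$, or lies on a circle.

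Suppose it is $p$. Then the quotient of the coefficients of $\rho$ and $\zeta$ is the same for the other two. This quotient is $\eta/(1+2\im)$ for $A_1(\eta)$, $A_2(\eta)$ and $B(\eta)$, and it has a different modulus for $C(\eta)$. We obtain (3). Suppose it is $R$. After subtracting $R$, the quotient is $\eta/(1-2\im)$ for $A_1(\eta)$, $A_2(-\eta)$ and $C(\eta)$, and it has a different modulus for $B(\eta)$. We obtain (4).

In the last case the triple consists of $A_1(\eta_1)$, $A_2(\eta_2)$ and either $B(\eta_3)$ or $C(\eta_3)$. The relation reads $\eta_1+4\eta_2=5\eta_3$ or $\eta_1-4\eta_2=5\eta_3$, respectively. As the moduli are equal, $\eta_1=\pm\eta_2=\eta_3$, and we are again in (3) or (4).
\end{proof}

\subsection{The toy model}
Put
\[
g=(J-\tfrac32)^{-1/2},\qquad\theta=Jg^2=1+\tfrac32g^2 .
\]
The mode $\zeta_0$ is decoupled, and we ignore it until Section \ref{sec:approx}. For $k\in\Z$ write $a_k=e^{\im k^2t}\hat q(k)$. In each cell give the amplitudes the following values:
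\[
\begin{array}{c|c|c|c|c|c|c}
A_i(\pm\eta_i^*)&A_i(U)&B(U)&C(U)&R&R+k_*,\ R+l_*&R+k_*+l_*\\ \hline
v&gw&ge^{-\im p^2t}b&gc&r&f&e^{2\im nt}h
\end{array}
\]
By Proposition \ref{prop:Lambda}, they solve \eqref{reduced} provided that
\begin{equation}\label{toyq}
\im\partial_tq=-\partial_x^2q+|q|^2q-2\|q\|_{L^2}^2q+4\theta g\sum_{j=1}^m\bar b_jw_j^2e^{\im p_jx}
\end{equation}
and that, in each cell (we omit the index $j$),
\begin{equation}\label{toy}
\begin{aligned}
\im\dot v&=-|v|^2v+2\theta\bar vw^2, & \im\dot r&=-|r|^2r+2f^2\bar h+4\theta g\bar cw^2,\\
\im\dot w&=2|w|^2w+2\bar wv^2+2g\Gamma\bar w, & \im\dot f&=-|f|^2f+2rh\bar f,\\
\im\dot b&=(2|b|^2-p^2)b+2g\ol{\hat q(p)}w^2,\qquad & \im\dot h&=(2n-|h|^2)h+2f^2\bar r,\\
\im\dot c&=2|c|^2c+2g\bar rw^2, & \Gamma&:=\hat q(p)b+rc .
\end{aligned}
\end{equation}
We study this \emph{toy model} on $\cX=H^1(\T)\times\C^{7m}$, for all small real $g$ and with $\theta=1+\frac32g^2$. Each cell has the first integrals
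\begin{equation}\label{int1}
|v|^2+\theta(|w|^2+|b|^2+|c|^2),\qquad|f|^2+|h|^2,\qquad|r|^2-|h|^2-2\theta|c|^2,
\end{equation}
which bound all its variables. Also conserved are
\begin{equation}\label{int2}
\|q\|_{L^2}^2-2\theta\sum_j|b_j|^2\qquad\text{and}\qquad H_1(q)+\sum_jH^{\rm cell}_j ,
\end{equation}
where
\begin{align*}
H^{\rm cell}={}&2n|h|^2-\tfrac12|r|^4-|f|^4-\tfrac12|h|^4+4\Re(rh\bar f^2)+2\theta(|b|^4-p^2|b|^2+|c|^4)\\
&-2|v|^4+4\theta|w|^4+8\theta\Re\big((v^2+g\Gamma)\bar w^2\big).
\end{align*}
So the toy model has a global flow $\Psi_g^t$, which is smooth in the datum and in $g$. It commutes with each reflection $w_j\mapsto-w_j$. On the invariant set $\{w_j=0\}$, the $j$-th cell is decoupled from the rest.

\subsection{The inner dynamics}
On $\{w_1=\dots=w_m=0\}$ the flow does not depend on $g$. We call it the \emph{inner flow} $\Phi^t$. It is the product of $S^t$, of rotations of the variables $v,b,c$, and of the $(r,f,h)$ systems. Fix $0<\beta<1$ and the reference values
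\begin{equation}\label{ref}
|b|^2=|c|^2=|f|^2=|h|^2=\beta,\qquad|r|^2=2\beta .
\end{equation}
Implicit constants may depend on $\beta$, but not on $n$.

\begin{lemma}\label{lem:inner}
For $n$ large, the $(r,f,h)$ system has smooth action-angle variables on a neighborhood of the torus \eqref{ref} of size independent of $n$, and its frequency map is a local diffeomorphism. If the datum satisfies \eqref{ref} up to $O(1/n)$, then along the inner flow
\[
r(t)c(t)=\sum_{k\in\Z}\gamma_ke^{\im(k\Omega+\nu)t},\qquad\Omega=2n-\beta+O(1/n),\qquad\nu=O(1/n),
\]
where $|\gamma_0|\asymp1$, $|\gamma_1|\asymp1/n$, and $\gamma_k=O(n^{-2})$ uniformly for $k\neq0,1$.
\end{lemma}

\begin{proof}
The Hamiltonian of this system, divided by $n$, is $2|h|^2+n^{-1}H_4$ with $H_4$ quartic. It commutes with $|f|^2+|h|^2$ and $|r|^2-|h|^2$. The three functions are independent near the torus, also for $1/n=0$. So the Liouville--Arnold construction gives action-angle variables which are smooth in $1/n$, are equivariant under the two phase symmetries, and reduce to polar coordinates at $1/n=0$.

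In these variables the Hamiltonian is $2n|h|^2$ plus the average of $H_4$, up to an error $O(1/n)$ in $C^2$. Hence, up to $O(1/n)$ in $C^1$, the frequencies are
\[
\omega_r=-|r|^2,\qquad\omega_f=-|f|^2,\qquad\omega_h=2n-|h|^2 .
\]
This proves the first claim. By equivariance, $r(t)=e^{-\im\omega_rt}\sum r_ke^{\im k\Omega t}$ with $\Omega=\omega_r+\omega_h-2\omega_f$. Moreover $r,f,h$ differ from uniform rotations by $O(1/n)$. Inserting this in the equation for $r$ gives
\[
|(\omega_r-k\Omega)r_k|=2\beta^{3/2}\delta_{k1}+O(1/n)\qquad(k\neq0).
\]
Finally, $c$ rotates with frequency $2|c|^2=-\omega_r+O(1/n)$.
\end{proof}

Let $\cM$ be the open subset of $\{w_1=\dots=w_m=0\}$ where, in each cell, $vbc\neq0$ and $(r,f,h)$ lies in the domain of Lemma \ref{lem:inner}, which we take to be a union of tori. The group $\G=\T^{6m}$ acts on $\cM$ by translating the angles of the cells. The map from the $6m$ actions of the cells to their frequencies is a local diffeomorphism. Every inner orbit in $\cM$ is almost periodic.

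\section{Invariant manifolds and the scattering map}\label{sec:manifolds}

In this section $\beta$ and $n$ are fixed.

\subsection{The inclination property}
For $X\in\cM$, let $W^u(X)$ be the set of $P\in\cX$ such that $\Psi_g^tP-\Phi^tX\to0$ exponentially as $t\to-\infty$. Define $W^s(X)$ in the same way with $t\to+\infty$. For $D\subset\cX$, the set
\[
\omega_g(D)=\bigcap_{T>0}\ol{\bigcup_{t\geq T}\Psi_g^tD}
\]
is closed and invariant. The next result is classical for compact normally hyperbolic manifolds. As $\cM$ has infinite dimension, we prove it, using the boundary value problem of Shilnikov \cite{Shilnikov}.

\begin{proposition}\label{prop:lambda}
Let $\cK\subset\cM$ be the product of a Birkhoff torus and a $\G$-orbit. There are a neighborhood $\cO$ of $\cK$ in $\cM$, invariant under $\Phi^t$ and $\G$, and a ball $\cB_0\subset\R^m$ centered at $0$, such that the following holds for small $|g|$.
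\begin{enumerate}
\item There are embeddings $P^s,P^u:\cO\times\cB_0\to\cX$, smooth also in $g$, with $P^{s}(X,\cB_0)\subset W^{s}(X)$ and $P^{u}(X,\cB_0)\subset W^{u}(X)$. If $P\in W^u(X)$, then $\Psi_g^{-t}P\in P^u(\Phi^{-t}X,\cB_0)$ for large $t$. The analogous statement holds for $W^s(X)$.
\item If a smooth $m$-dimensional disc $D$ meets the image of $P^s$ transversally at a point of $P^s(X',\cB_0)$, then $W^u(X')\subset\omega_g(D)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ collect all the variables except the $w_j$, written in Birkhoff and action-angle coordinates. Then $\Phi^t$ preserves the distance to $\cK$, and by \eqref{poly} its derivatives grow polynomially near $\cK$. With $z_j=w_j/v_j$, the toy model takes the form
\[
\dot X=\mathcal V(X)+A(X,z),\qquad\dot z=Lz+E(X,z).
\]
Here $\mathcal V$ generates $\Phi^t$, the maps $A$ and $E$ are smooth, $A=O(|z|^2)$ and $E(X,0)=0$. The linear part is $(Lz)_j=-\im\mu_j(z_j+2\bar z_j)$, where $\mu_j$ is the value of $|v_j|^2$ on $\cK$. Its eigenvalues are $\pm\sqrt3\mu_j$, and we split $z=(z^s,z^u)$ accordingly. The derivative $D_zE$ is as small as we wish when $g$, $z$ and $\dist(X,\cK)$ are small. Let $\kappa=\frac12\min\mu_j$.

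For $1\leq T\leq\infty$ we look for a solution on $[0,2T]$ with
\begin{equation}\label{bvp}
X(T)=\Phi^TX^+,\qquad z^s(0)=\sigma^s,\qquad z^u(2T)=\sigma^u .
\end{equation}
For $T=\infty$ the first condition means $\Phi^{-t}X(t)\to X^+$, and the last one is dropped. We require $|z(t)|\leq\varrho\,\mathsf w(t)$, where $\mathsf w(t)=e^{-\kappa t}+e^{-\kappa(2T-t)}$ and $\varrho$ is small.

Given such a function $z$, we first solve for $X$. Fix $t$. For $t'$ between $T$ and $t$, the function $\tilde X(t')=\Phi^{t-t'}X(t')$ satisfies
\[
\frac{d\tilde X}{dt'}=D\Phi^{t-t'}\,A\big(\Phi^{t'-t}\tilde X,z(t')\big),\qquad\tilde X(T)=\Phi^tX^+ .
\]
In this range $|z(t')|\leq2\varrho\,\mathsf w(t)e^{-\kappa|t-t'|}$, which absorbs the polynomial factors. So $X(t)=\Phi^tX^++O(\varrho^2\mathsf w(t)^2)$ is well defined, and a variation $\delta z$ of $z$ produces a variation
\begin{equation}\label{deltaX}
\|\delta X(t)\|\leq C\varrho\,\Big|\int_T^t\la t-t'\ra^Ce^{-\kappa|t-t'|}|\delta z(t')|\,dt'\Big| .
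\end{equation}
It remains to solve
\[
z^s(t)=e^{tL}\sigma^s+\int_0^te^{(t-t')L}E^s\,dt',\qquad z^u(t)=e^{(t-2T)L}\sigma^u-\int_t^{2T}e^{(t-t')L}E^u\,dt' .
\]
For $|\sigma^s|,|\sigma^u|\ll\varrho$, the right-hand side preserves the bound $|z|\leq\varrho\,\mathsf w$. By \eqref{deltaX} and $D_XE=O(|z|)$, it is a contraction, uniformly in $T$, for each of the norms
\[
\sup|z|/\mathsf w,\qquad\sup|z|/\mathsf w^{1/2},\qquad\sup e^{-\kappa t/2}|z| .
\]
The first norm gives a unique solution. Its derivatives in $(X^+,\sigma^s,\sigma^u,g)$ solve the linearized equation, where the sources gain factors $\la t\ra^C$. Using the second norm, we find that the solution is smooth in these parameters. Its derivatives at $t=0$ are bounded if $T=\infty$, and are $O(T^C)$ otherwise.

For $T=\infty$, we define $P^s(X^+,\sigma^s)$ to be the value at $t=0$. Its components $(X,z^s)$ are $C^1$-close to $(X^+,\sigma^s)$, so it is an embedding. Along any orbit in $W^s(X)$, the function $z$ eventually solves a small linear perturbation of $\dot z=Lz$ and tends to zero. Hence it decays at least at rate $\kappa$, and uniqueness applies. Reversing time gives $P^u$. This proves (1).

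Now let $T$ be finite. By the third norm, changing $\sigma^u$ moves the initial point by $O(e^{-\kappa T})$. The orbit of $P^s(X^+,\sigma^s)$ solves \eqref{bvp} with some $\sigma^u$ and with $X^+$ changed by $O(T^Ce^{-2\kappa T})$. The same reasoning applies at the other end. So, for some $c>0$, the solution of \eqref{bvp} satisfies
\begin{equation}\label{ends}
\begin{aligned}
(X,z)(0)&=P^s(X^+,\sigma^s)+O(e^{-cT}),\\
(X,z)(2T)&=P^u(\Phi^{2T}X^+,\sigma^u)+O(e^{-cT}).
\end{aligned}
\end{equation}
By interpolation with the bound on second derivatives, the first estimate also holds in $C^1$, with a smaller $c$.

Under the hypothesis of (2), fix $\sigma^u\in\cB_0$. For large $T$, the inverse function theorem gives $X^+=X'+O(e^{-cT})$ and $\sigma^s$ such that $(X,z)(0)\in D$. The end point of this orbit is $P^u(\Phi^{2T}X',\sigma^u)+o(1)$. By almost periodicity, $\Phi^{2T}X'$ accumulates at $\Phi^{-t}X'$ for every $t$. Hence $P^u(\Phi^{-t}X',\cB_0)\subset\omega_g(D)$, and (2) follows from (1).
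\end{proof}

\subsection{The separatrix}
For $g=0$, the pair $(v,w)$ of a cell is an autonomous system, the pendulum. It conserves
\[
\mu=|v|^2+|w|^2\qquad\text{and}\qquad\mathsf K=|v|^2|w|^2+\tfrac32|w|^4+2\Re(\bar v^2w^2).
\]
On the level $\mu=1$, $\mathsf K=0$, the function $y=|w|^2$ satisfies
\[
\dot y^2=12y^2(1-\tfrac52y)(1-\tfrac12y),\qquad\tfrac d{dt}\arg w=1-\tfrac32y .
\]
This gives a homoclinic solution $(v_*,w_*)$ with
\begin{equation}\label{sep}
w_*(t)^2=y(t)\exp\Big(\im\int_0^t(2-3y)\Big),\qquad y(t)=\frac1{\frac32+\cosh(2\sqrt3\,t)} .
\end{equation}
As $t\to\pm\infty$, $e^{-\im t}v_*(t)$ converges exponentially to a number $e^{\im\varphi_\pm}$. We shall need the Fourier transform
\[
F(\omega)=\int_\R e^{\im\omega t}\,\ol{w_*(t)}^{\,2}\,dt .
\]

\begin{lemma}\label{lem:F}
Let $\varkappa=\pi/(2\sqrt3)$. The function $F$ is real analytic, $F(0)\neq0$, and $|F(\omega)|\leq Ce^{-\varkappa|\omega|}$. Moreover, there are $c_0,L_0>0$ such that every interval of length $L_0$ in $[L_0,\infty)$ contains an interval of length $c_0$ on which $|F(\omega)|\geq c_0e^{-\varkappa\omega}$.
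\end{lemma}

The proof is in Appendix \ref{app}.

\subsection{The scattering map}
Fix a cell and a point $X\in\cM$, with $\mu=|v|^2$. For $g=0$, the set $W^u(X)$ contains the orbits on which this pendulum follows
\[
(v_\tau,w_\tau)(t)=v\,e^{\im(\mu\tau-\varphi_-)}\,(v_*,w_*)(\mu(t-\tau)),\qquad\tau\in\R,
\]
and all the other variables follow the inner flow. With $\Gamma(t)$ evaluated along $\Phi^tX$, set
\[
Z(\tau)=\int_\R\Gamma(t)\,\ol{w_\tau(t)}^{\,2}\,dt=Z_1(\tau)+Z_2(\tau).
\]
Here $Z_1$ and $Z_2$ are the contributions of $\hat q(p)b$ and of $rc$.

\begin{proposition}\label{prop:scat}
Suppose that, at $X_*\in\cM$, the function $\Re Z$ has a nondegenerate critical point $\tau$. Then there is a map $\Sigma_g(X)\in\cM$, smooth in $(X,g)$ near $(X_*,0)$, with the following properties.
\begin{enumerate}
\item For $g\neq0$, one has $W^u(\Sigma_gX)\subset\omega_g(W^u(X))$.
\item $\Sigma_0\in\G$ and $\Sigma_0^{-1}\Sigma_g=\mathrm{Id}+gY+O(g^2)$. The smooth field $Y$ does not move the other cells, and it preserves \eqref{int1} and \eqref{int2} with $\theta=1$.
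\item At $X_*$, the derivatives of $q$ and of $\mu=|v|^2$ along $Y$ are
\[
Y^q=\int_\R DS^{-t}(S^tq)\big[-4\im\,\ol{b(t)}\,w_\tau(t)^2e^{\im px}\big]\,dt,\qquad Y^\mu=4\Im Z(\tau).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We first work in the invariant subspace where $w=0$ in the other cells. From \eqref{toy},
\begin{align}
\dot\mu&=4g\Im(\Gamma\bar w^2)+O(g^2|w|^2),\label{mudot}\\
\frac d{dt}\big(\mathsf K+2g\Re(\Gamma\bar w^2)\big)&=2g\Re\big((\dot\Gamma-2\im\mu\Gamma)\bar w^2\big)+O(g^2|w|^2).\label{Kdot}
\end{align}
Proposition \ref{prop:lambda}(1) continues the curve $\tau\mapsto(v_\tau,w_\tau)(0)$ to a curve in $W^u(X)$, smoothly in $(X,\tau,g)$. Follow it up to a fixed large time, at which the unperturbed orbit lies in the image of $P^s$. For $g=0$, that image is locally the regular hypersurface $\mathsf K=0$. For small $g$ it therefore has an equation $\mathsf K-g\mathsf K^s=0$, with $\mathsf K^s$ smooth.

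Integrate \eqref{Kdot} backward along the unstable orbits and forward along the stable ones. Since $\partial_\tau w_\tau=\im\mu w_\tau-\partial_tw_\tau$, we find that on our curve
\[
\mathsf K-g\mathsf K^s=2g\Re\int_\R(\dot\Gamma-2\im\mu\Gamma)\bar w_\tau^2\,dt+O(g^2)=2g\Re Z'(\tau)+O(g^2).
\]
After dividing by $g$, the implicit function theorem gives a simple zero, which depends smoothly on $(X,g)$. We define $\Sigma_gX$ by requiring that the corresponding orbit lie in $W^s(\Sigma_gX)$.

For $g\neq0$, the intersection is transversal in the subspace. By the reflection symmetries, each remaining variable $z_k$ splits off from the variational equation along the orbit. It solves, on all of $\R$, an $O(g)$ perturbation of a constant hyperbolic equation, so its stable and unstable lines are distinct. Thus the intersection is transversal in $\cX$, and Proposition \ref{prop:lambda}(2) gives (1).

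The map $\Sigma_0$ rotates $v$ by $\varphi_+-\varphi_-$. The first integrals take the same values at $X$ and at $\Sigma_gX$, and the other cells are decoupled. This gives (2). Finally, (3) follows by integrating over $\R$ the identity \eqref{mudot} and the identity
\[
\frac d{dt}S^{-t}q(t)=DS^{-t}(q(t))\big[-4\im\theta g\bar bw^2e^{\im px}\big].\qedhere
\]
\end{proof}

\section{Drift along the one-dimensional tori}\label{sec:drift}

Let $q_0$ and $G_1,\dots,G_m$ be as in Proposition \ref{prop:word}, and put $q_j=G_jq_{j-1}$. We attach the $j$-th cell to $p_j$.

\begin{theorem}\label{thm:toy}
Given $0<\beta<1$, there are $n$ and points $X_0,X_m\in\cM$ with the following properties. Their $q$-components are $q_0$ and $q_m$. All the cell variables of $X_0$ have squared modulus at most $2\beta$. For every open ball $\cB\subset\cX$ centered at $X_0$, the point $X_m$ (which may depend on $\cB$) satisfies
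\[
\dist(X_m,\omega_g(\cB))\to0\qquad\text{as }g\to0^+ .
\]
\end{theorem}

\subsection{Choice of the parameters}
Choose $C_0$ such that $|H_1|<C_0$ on all the circles $\{\cR_{p_j,\alpha}S^{t_j}q_{j-1}:\alpha\in\R\}$. These circles lie in
\[
\cD=\big\{q\in H^1(\T):\ |H_1(q)|<C_0,\ \ \big|\|q\|_{L^2}^2-\|q_0\|_{L^2}^2\big|<1/n\big\}.
\]
For $\mu_0\in[\beta,2\beta]$, let $\cI=(\mu_0-n^{-2},\mu_0+n^{-2})$. Let $X_0$ have $q=q_0$, and let each of its cells satisfy \eqref{ref} and $|v|^2=\mu_0$.

Suppose that a cell starts on the inner orbit of this state. Suppose that it then exchanges mass and energy with $q$, while $(q,\mu)$ stays in $\cD\times\cI$ and the quantities \eqref{int1}, \eqref{int2} are conserved, with $\theta=1$ and $w=0$. The cell variables stay bounded, so the energy shows that $2n|h|^2$ changes by $O(1)$. The other integrals then give
\begin{equation}\label{near}
\text{the cell satisfies \eqref{ref} up to an error $C_1/n$,}
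\end{equation}
where $C_1$ does not depend on $n$ or $\mu_0$. This is the purpose of the parallelogram.

\begin{lemma}\label{lem:Z2}
For $n$ large, one can choose $\mu_0\in[\beta,2\beta]$ so that the following holds whenever \eqref{near} holds and $\mu\in\cI$. The function $\Im(\ol{Z_2'}Z_2'')$ never vanishes, and $|Z_2|$ is periodic and not constant.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:inner}, up to a constant factor of modulus one,
\[
Z_2(\tau)=e^{\im(\nu-2\mu)\tau}\sum_kd_ke^{\im k\Omega\tau},\qquad d_k=\gamma_kF\Big(\frac{k\Omega+\nu}\mu\Big).
\]
We have $(\Omega+\nu)/\mu=(2n-\beta)/\mu_0+O(1/n)$. Choose $\mu_0$ so that $(2n-\beta)/\mu_0$ is the midpoint of one of the intervals of length $c_0$ in Lemma \ref{lem:F}. With $\epsilon_n=n^{-1}e^{-2\varkappa n/\mu_0}$, we get
\[
|d_0|\asymp1,\qquad|d_1|\asymp\epsilon_n,\qquad\sum_{k\neq0,1}k^2|d_k|=O(\epsilon_n/n).
\]
Thus $Z_2$ is $o(1)$-close in $C^2$ to $d_0e^{\im(\nu-2\mu)\tau}$, which gives the first claim. The second follows from
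\[
|Z_2|^2=|d_0|^2+2\Re(\bar d_0d_1e^{\im\Omega\tau})+o(\epsilon_n).\qedhere
\]
\end{proof}

We now fix such $n$ and $\mu_0$, and a ball $\cB$ centered at $X_0$.

\subsection{The accessible set}
Let $\cA_g$ be the interior in $\cM$ of $\{X:W^u(X)\subset\omega_g(\cB)\}$. It is invariant under $\Phi^t$ and contained in $\omega_g(\cB)$. Set
\[
\cZ=\{X\in\cM:\ \dist(X,\cA_g)\to0\text{ as }g\to0^+\}.
\]

\begin{lemma}\label{lem:access}
The set $\cZ$ is closed in $\cM$, contains $X_0$, and is invariant under $\Phi^t$ and $\G$. It is also invariant under the local forward flow of every field $Y$ given by Proposition \ref{prop:scat}.
\end{lemma}

\begin{proof}
Closedness and invariance under $\Phi^t$ are clear. For $X\in\cM$ near $X_0$, the ball $\cB$ contains a small disc through $X$ transversal to the image of $P^s$. By Proposition \ref{prop:lambda}(2), $X_0\in\cA_g$ for small $g$.

Let $\cO$ be as in Proposition \ref{prop:lambda} and let $g$ be small. By part (1) of that proposition, the set $\{X\in\cO:W^u(X)\subset\omega_g(\cB)\}$ is closed in $\cO$. Consider the points at which no nontrivial integer combination of the $6m$ frequencies of the cells lies in the countable group generated by the $\omega_k(q)$. They are dense, because the frequency map of the cells is a local diffeomorphism. By Kronecker's theorem, the closure of the inner orbit of such a point contains its $\G$-orbit. It follows that $\cA_g\cap\cO$ is $\G$-invariant, and hence so is $\cZ$.

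The map $\Sigma_g$ is a local diffeomorphism. By Proposition \ref{prop:scat}(1), the map $\Sigma_0^{-1}\Sigma_g=\mathrm{Id}+gY+O(g^2)$ therefore sends points of $\cA_g$ to $\cA_g$. For small $t>0$, its iterate of order $\lfloor t/g\rfloor$ converges to the time $t$ flow of $Y$, uniformly near $X_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toy}]
We construct by induction points $X_j\in\cZ$ with $q$-component $q_j$, whose cells of index larger than $j$ lie on the inner orbits of their initial states. Suppose that $X_{j-1}$ is given. From now on we use only the $j$-th cell.

Let $\cZ_j$ consist of the points of $\cZ$ with $(q,\mu)\in\cD\times\cI$ at which the other cells, and the quantities \eqref{int1} and \eqref{int2} with $\theta=1$, are the same as at $\Phi^{t_j}X_{j-1}$. By \eqref{near}, the $j$-th cell stays in a compact set. So the projection $\cF$ of $\cZ_j$ to $\cD\times\cI$ is relatively closed.

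On $\cZ_j$, the frequency $\nu_b=2|b|^2-p^2$ of $b$ is an affine function of $\|q\|_{L^2}^2$. For $\chi$ in the Schwartz class, set
\[
\cL_q(\chi)=\int_\R DS^{-t}(S^tq)\big[e^{\im\nu_b(q)t}\chi(t)e^{\im px}\big]\,dt .
\]
By \eqref{poly}, this is smooth in $q$, and it is real linear and continuous in $\chi$. We also write $\chi_{\mu,\tau}(t)=w_*(\mu(t-\tau))^2$.

\smallskip
\noindent{\bf Step 1:} \emph{at every $(q,\mu)\in\cF$, the vectors $(0,1)$ and $(\cL_q(\lambda\chi_{\mu,\tau}),0)$ are admissible, for all $\lambda\in\C$ and $\tau\in\R$.}

Take a point of $\cZ_j$ above $(q,\mu)$ and fix $\tau$. Using $\G$, we may rotate $b$, advance $(c,r,f,h)$ along the inner flow, and rotate $c$. This replaces $Z$ by
\[
\tilde Z=e^{\im\alpha}Z_1+e^{\im\alpha'}Z_2(\cdot+\tau'),
\]
with arbitrary $\alpha,\alpha',\tau'$. Whenever $\tau$ is a nondegenerate critical point of $\Re\tilde Z$, Proposition \ref{prop:scat} and Lemma \ref{lem:access} give a local forward flow on $\cZ_j$. Conjugated back by the element of $\G$, it moves $(q,\mu)$ with velocity
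\begin{equation}\label{kick}
\big(\cL_q(e^{-\im\alpha}\lambda_0\chi_{\mu,\tau}),\ 4\Im\tilde Z(\tau)\big),
\end{equation}
where $\lambda_0\neq0$ does not depend on $\alpha,\alpha',\tau'$. Adding $\pi$ to $\alpha$ and $\alpha'$ reverses \eqref{kick}. Composing these flows, we see that every linear combination of the vectors \eqref{kick} is admissible.

Choose $\alpha$ with $\Re(e^{\im\alpha}Z_1'(\tau))=0$. For any $\tau'$, take $e^{\im\alpha'}=\pm\im\ol{Z_2'}/|Z_2'|$, where $Z_2$ and its derivatives are evaluated at $\tau+\tau'$. Then $\tau$ is a critical point, and
\begin{align*}
\Re\tilde Z''(\tau)&=\Re(e^{\im\alpha}Z_1''(\tau))\mp\Im(\ol{Z_2'}Z_2'')/|Z_2'|,\\
\Im\tilde Z(\tau)&=\Im(e^{\im\alpha}Z_1(\tau))\pm\Re(\ol{Z_2'}Z_2)/|Z_2'| .
\end{align*}
By Lemma \ref{lem:Z2}, for one choice of the sign the first expression is nonzero for all $\tau'$. By the same lemma, $\Re(\ol{Z_2'}Z_2)$ takes both signs as $\tau'$ varies. Subtracting two of the vectors \eqref{kick}, we find $(0,1)$ in their span.

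If $\alpha$ is changed slightly, we can adjust $\alpha'$ to keep a nondegenerate critical point at $\tau$, since $Z_2'\neq0$. The corresponding numbers $e^{-\im\alpha}\lambda_0$ span $\C$. This completes Step 1.

\smallskip
\noindent{\bf Step 2:} \emph{the rotation of $\hat q(p)$.}

By Step 1 the constant field $(0,1)$ is tangent to $\cF$. Hence $\cF=\cQ\times\cI$, with $\cQ$ relatively closed in $\cD$. By Step 1 again, the field $q\mapsto\cL_q(\lambda\chi_{\mu,\tau})$ is tangent to $\cQ$ for all $\lambda$, $\tau$ and all $\mu\in\cI$.

For every real $\omega$, Lemma \ref{lem:F} gives a $\mu\in\cI$ with $F(\omega/\mu)\neq0$. So the Fourier transform of a tempered distribution which annihilates all the $\chi_{\mu,\tau}$ has empty support. The functions $\lambda\chi_{\mu,\tau}$ therefore span a dense subspace of the Schwartz class.

Letting $\chi$ approach a multiple of the Dirac mass at $0$, we conclude that the closed span of the tangent fields at $q$ contains $\C e^{\im px}$. By (T), the flow of the field $\im\hat q(p)e^{\im px}$ preserves $\cQ$. The orbit of $S^{t_j}q_{j-1}\in\cQ$ under this flow stays in $\cD$ and passes through $q_j$. Hence $q_j\in\cQ$, and we take for $X_j$ a point of $\cZ_j$ above it.
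\end{proof}

\section{Fast growth for the resonant system}\label{sec:fast}

This section prepares the second statement of Theorem \ref{thm:main}. Set
\[
\mathcal N(a,a',a'')_\xi=\sum_{k,l\in\Z^2,\ k\cdot l=0}a_{\xi+k}\,\bar a'_{\xi+k+l}\,a''_{\xi+l},\qquad\xi\in\Z^2 .
\]

\begin{theorem}\label{thm:res}
Let $s,K,\delta,T_0,T$ be as in Theorem \ref{thm:main}(2). The system $\im\dot a=\mathcal N(a,a,a)$ has a solution in $C^1([0,T];\ell^1)$ such that $a(0)$ is rapidly decreasing, $\|a(0)\|_{\ell^2}<\delta$, and
\[
\sum|\xi|^{2s}|a_\xi(T_0)|^2>K^2\sum|\xi|^{2s}|a_\xi(0)|^2>0 .
\]
\end{theorem}

\subsection{Two weakly coupled Gaussians}
For functions on $\R^2$, define
\begin{align*}
\cT(f_1,f_2,f_3)&=\int_\R e^{-\im\sigma\Delta}\big(e^{\im\sigma\Delta}f_1\;\ol{e^{\im\sigma\Delta}f_2}\;e^{\im\sigma\Delta}f_3\big)\,d\sigma,\\
\cE(f_1,f_2)&=\iint|e^{\im\sigma\Delta}f_1|^2|e^{\im\sigma\Delta}f_2|^2\,dx\,d\sigma .
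\end{align*}
Integration in $\sigma$ produces the measure $\delta(k\cdot l)\,dk\,dl$. So, as in \cite{FGH}, there is $c>0$ such that
\begin{equation}\label{CRfourier}
\widehat{\cT}(\xi)=c\int_0^\pi\!\!\iint_{\R^2}\hat f_1(\xi+k)\,\ol{\hat f_2(\xi+k+l)}\,\hat f_3(\xi+l)\,dt_1\,dt_2\,d\vartheta,\quad k=t_1e^{\im\vartheta},\ l=\im t_2e^{\im\vartheta}.
\end{equation}
We consider the system
\begin{equation}\label{CR}
\im\dot f_1=\cT(f_1,f_1,f_1)+\kappa\cT(f_2,f_2,f_1),\qquad
\im\dot f_2=\cT(f_2,f_2,f_2)+\kappa\cT(f_1,f_1,f_2).
\end{equation}
By the Strichartz inequality, $\cT$ is bounded on $L^2$. The masses $m_j=\|f_j\|_{L^2}^2$ are conserved, and so is $\cE(f_1,f_1)+\cE(f_2,f_2)+2\kappa\cE(f_1,f_2)$. Hence the solutions are global, and radial data stay radial. If $P$ is a component of $x$ or of $-\im\nabla$, then
\begin{equation}\label{leibniz}
P\cT(f_1,f_2,f_3)=\cT(Pf_1,f_2,f_3)-\cT(f_1,Pf_2,f_3)+\cT(f_1,f_2,Pf_3).
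\end{equation}
By induction and Gronwall's inequality, the Schwartz class is preserved.

\begin{proposition}\label{prop:CR}
Let $s>0$, $s\neq1$, and $K>0$. For all small $\kappa>0$, system \eqref{CR} has a Schwartz solution for which $\|f_1\|_{\dot H^s}^2+\|f_2\|_{\dot H^s}^2$ is, at some time $t_*>0$, more than $K^2$ times its initial value.
\end{proposition}

\begin{proof}
By a Gaussian we mean a function $\lambda e^{-\gamma|x|^2}$ with $\lambda,\gamma\in\C$ and $\Re\gamma>0$. We use Foschi's theorem \cite{Foschi}: one has $\cE(f,f)\leq\frac14\|f\|_{L^2}^4$, and for radial $f$ equality holds exactly for the Gaussians.

\smallskip
\noindent{\bf Step 1:} \emph{second moments.} Let $e_\tau=(\tau,1)^T$, and define a symmetric $2\times2$ matrix $Q(f)$ by
\[
e_\tau^TQ(f)e_\tau=\|xe^{\im\tau\Delta}f\|_{L^2}^2=\|(x-2\im\tau\nabla)f\|_{L^2}^2 .
\]
Write $u_j=e^{\im\sigma\Delta}f_j$, $\rho_j=|u_j|^2$ and $P=x-2\im(\tau-\sigma)\nabla$. By \eqref{leibniz},
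\[
\tfrac d{dt}Q(f_1)=\Xi(f_1,f_1)+\kappa\Xi(f_1,f_2),
\]
and symmetrically for $f_2$, where
\begin{align}
e_\tau^T\Xi(f_1,f_2)e_\tau&=4\iint\Im(\bar u_2Pu_2)\cdot\Re(\bar u_1Pu_1)\,dx\,d\sigma\label{Xi}\\
&=-4\iint\big[(\tau-\sigma)\rho_1\,x\cdot\nabla\rho_2+(\tau-\sigma)^2\rho_2\,\partial_\sigma\rho_1\big]\,dx\,d\sigma .\notag
\end{align}
The second line uses $\Im(\bar u_2Pu_2)=-(\tau-\sigma)\nabla\rho_2$ and the continuity equation. Adding the same expression with the indices exchanged gives
\[
-4\int_\R\partial_\sigma\Big[(\tau-\sigma)^2\int\rho_1\rho_2\,dx\Big]d\sigma .
\]
This vanishes, because the bracket tends to the same multiple of $\int|\hat f_1\hat f_2|^2$ at $\pm\infty$. So $\Xi$ is antisymmetric in its arguments, and
\begin{equation}\label{Qdot}
\tfrac d{dt}Q(f_1)=-\tfrac d{dt}Q(f_2)=\kappa\,\Xi(f_1,f_2).
\end{equation}

Moreover, $\Xi$ is continuous along sequences which converge weakly in $\{f\in H^1:xf\in L^2\}$. Indeed, such sequences converge strongly in $L^2$, so $u_j$ converges in $L^4_{\sigma,x}$. The functions $Pu_j$ are free waves with weakly convergent $L^2$ data. They are bounded in $L^4_{\sigma,x}$ and, by local smoothing, converge in $L^2_{\rm loc}$. Thus $\bar u_jPu_j$ converges in $L^2_{\sigma,x}$.

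\smallskip
\noindent{\bf Step 2:} \emph{the law for Gaussians.} Let $\mathsf G_j$ be Gaussians of mass $m_j$. Then $Q(\mathsf G_j)=m_jA_j$ with $A_j>0$ and $\det A_j=4$. Every such matrix occurs, and it determines $\mathsf G_j$ up to a phase. With $\mathsf q_j(\sigma)=e_\sigma^TA_je_\sigma$, we have
\[
\rho_j=\frac{m_j}{\pi\mathsf q_j}e^{-|x|^2/\mathsf q_j},\qquad\Re(\bar u_1Pu_1)=\frac{e_\tau^TA_1e_\sigma}{\mathsf q_1}\,x\rho_1 .
\]
Let $\mathsf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, so that $\tau-\sigma=e_\tau^T\mathsf Je_\sigma$, and let $A=A_1+A_2$. Integrating \eqref{Xi} in $x$ gives
\[
e_\tau^T\Xi(\mathsf G_1,\mathsf G_2)e_\tau=\frac{8m_1m_2}\pi\int_\R\frac{e_\tau^T\mathsf Je_\sigma\,e_\sigma^TA_1e_\tau}{(e_\sigma^TAe_\sigma)^2}\,d\sigma .
\]
We have $\int e_\sigma e_\sigma^T(e_\sigma^TAe_\sigma)^{-2}d\sigma=\frac\pi2(\det A)^{-1/2}A^{-1}$ and $\mathsf JA^{-1}=A\mathsf J/\det A$. Hence
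\begin{equation}\label{law}
\Xi(\mathsf G_1,\mathsf G_2)=\frac{2m_1m_2}{(\det A)^{3/2}}\,(A_2\mathsf JA_1-A_1\mathsf JA_2).
\end{equation}
Suppose that $m_1A_1+m_2A_2=\lambda I$. Then the system $m_1\dot A_1=-m_2\dot A_2=\Xi(\mathsf G_1,\mathsf G_2)$ has the solution
\[
A_j^*(t)=e^{\omega t\mathsf J}A_j(0)e^{-\omega t\mathsf J},\qquad\omega=2\lambda(\det A)^{-3/2}>0 .
\]

\smallskip
\noindent{\bf Step 3:} \emph{the limit $\kappa\to0$.} Solve \eqref{CR} with such Gaussians as data. By \eqref{Qdot}, $Q(f_j)\leq\lambda I$ for all times. By conservation of the Hamiltonian, $\cE(f_j,f_j)=\frac14m_j^2+O(\kappa)$.

Let $\eps>0$. By weak compactness, Step 1 and Foschi's theorem, if $\kappa$ is small then at each time there are Gaussians $\mathsf G_j$ of mass $m_j$ with
\[
\|f_j-\mathsf G_j\|_{L^2}\leq\eps,\qquad Q(\mathsf G_j)\leq Q(f_j)+\eps I,\qquad|\Xi(f_1,f_2)-\Xi(\mathsf G_1,\mathsf G_2)|\leq\eps .
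\]
Take these Gaussians at time $t/\kappa$, and put
\[
D(t)=Q(f_1(t/\kappa))-m_1A_1^*(t)=m_2A_2^*(t)-Q(f_2(t/\kappa)).
\]
Then $A_j\leq(1+\eta)A_j^*$ with $\eta=C(|D|+\eps)$. These two matrices have the same determinant, so also $A_j\geq(1+\eta)^{-1}A_j^*$. Hence $|A_j-A_j^*|\leq C(|D|+\eps)$, and \eqref{Qdot} and \eqref{law} give $|\dot D|\leq C(|D|+\eps)$. Since $D(0)=0$, we conclude that, for each fixed $t$, the function $f_j(t/\kappa)$ converges in $L^2$, up to a phase, to the Gaussian with matrix $A_j^*(t)$.

\smallskip
\noindent{\bf Step 4:} \emph{choice of the Gaussians.} For $\alpha_1,\alpha_2>1$, take $m_1=1$ and $m_2=(\alpha_1-\alpha_1^{-1})/(\alpha_2-\alpha_2^{-1})$. Consider the two states
\[
(A_1,A_2)=\big(2\diag(\alpha_1^{\mp1},\alpha_1^{\pm1}),\ 2\diag(\alpha_2^{\pm1},\alpha_2^{\mp1})\big).
\]
For both, $m_1A_1+m_2A_2$ is scalar, and the rotation by $\omega t=\pi/2$ exchanges them. The quantity $\|\mathsf G_j\|_{\dot H^s}^2$ is proportional to $m_j(A_j)_{11}^s$. So the squared norms of the two states are proportional to
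\[
\alpha_1^{-s}+m_2\alpha_2^s\qquad\text{and}\qquad\alpha_1^s+m_2\alpha_2^{-s}.
\]
Let $\alpha_2\to\infty$. If $s>1$, the quotient of the first by the second tends to infinity. If $s<1$, it tends to $\alpha_1^{-2s}$, which is as small as we wish. We start from the state with the smaller norm, and conclude by Step 3 and Fatou's lemma.
\end{proof}

\subsection{From the lattice to the plane}
Let $\mathsf p$ be a prime, $\Lambda_1=\mathsf p\Z^2$ and $\Lambda_2=(1,0)+\mathsf p\Z^2$. For $B\geq2$ and a pair $\mathbf f=(f_1,f_2)$, let $E_B\mathbf f$ be the sequence equal to $\hat f_j(\xi/B)$ on $\Lambda_j$ and to zero elsewhere. Let
\[
\|a\|_B=\sup_\xi\la\xi/B\ra^3|a_\xi| .
\]

\begin{lemma}\label{lem:lattice}
We have $\|\mathcal N(a,a',a'')\|_B\leq CB^2\log B\,\|a\|_B\|a'\|_B\|a''\|_B$. Moreover, let $\mathbf T(\mathbf f)$ denote the right-hand side of \eqref{CR} with $\kappa=2/(\mathsf p+1)$. Then there is $c_{\mathsf p}>0$ such that, uniformly on bounded sets of Schwartz functions,
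\[
\Big\|\frac{\mathcal N(E_B\mathbf f,E_B\mathbf f,E_B\mathbf f)}{c_{\mathsf p}B^2\log B}-E_B\mathbf T(\mathbf f)\Big\|_B\to0\qquad\text{as }B\to\infty .
\]
\end{lemma}

\begin{proof}
We adapt the argument of \cite{FGH} to two cosets. If $k\cdot l=0$, then one of $|\xi+k|$ and $|\xi+l|$ is at least $|\xi|/\sqrt2$. By symmetry, for the first claim it suffices to bound
\[
\sum_{k\cdot l=0}\la(\xi+k)/B\ra^{-3}\la(\xi+k+l)/B\ra^{-3}.
\]
The terms with $k=0$ contribute $O(B^2)$. Otherwise $k=je$ and $l=\im j'e$, where $e$ is a primitive vector, taken up to sign, and $j,j'\in\Z$. The sum over $j'$ is $O(1+B/|e|)$. So the directions with $|e|>B$ contribute $O(B^2)$ in total, and each of the others contributes $O(B^2/|e|^2)$. This proves the first claim.

The operator \eqref{CRfourier} is bounded for the corresponding weighted supremum norm. By approximation, for the second claim we may thus assume that the $\hat f_j$ range over an equicontinuous family with fixed compact support.

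If $\xi+k$, $\xi+k+l$ and $\xi+l$ lie in $\Lambda_1\cup\Lambda_2$, then $k$ and $l$ are congruent to $0$ or $\pm(1,0)$ modulo $\mathsf p$. Since $k\cdot l=0$, one of them is congruent to $0$. Hence $\xi\in\Lambda_1\cup\Lambda_2$; say $\xi\in\Lambda_1$. The terms with $k\equiv l\equiv0$ involve only $f_1$, and all directions $e$ occur in them. The terms with $k\equiv(1,0)$ and $l\equiv0$ involve $(f_2,f_2,f_1)$, and only the directions with $\mathsf p\mid\Im e$ occur in them. The terms with $k$ and $l$ exchanged give the same sum again.

In each case, $j$ and $j'$ run over one residue class modulo $\mathsf p$. Uniformly for $|e|\leq B/\log B$, the sum over $j,j'$ is a Riemann sum. It equals $B^2\mathsf p^{-2}|e|^{-2}(\mathcal J(\arg e)+o(1))$, where $\mathcal J(\vartheta)$ is the inner double integral in \eqref{CRfourier}. The remaining terms contribute $O(B^2\log\log B)$. Primitive vectors are equidistributed jointly in angle and among the $\mathsf p+1$ directions modulo $\mathsf p$. Summing over $e$ gives the claim.
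\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Choose $\mathsf p$ so large that Proposition \ref{prop:CR} applies with $\kappa=2/(\mathsf p+1)$. Let $\mathbf f$ and $t_*$ be given by it, and put $N_B=c_{\mathsf p}B^2\log B$. By Lemma \ref{lem:lattice} and Gronwall's inequality, for large $B$ the solution of
\[
\im\dot a^B=N_B^{-1}\mathcal N(a^B,a^B,a^B),\qquad a^B(0)=E_B\mathbf f(0),
\]
exists on $[0,t_*T/T_0]$ and satisfies $\|a^B-E_B\mathbf f\|_B\to0$ there. Comparing with Riemann sums, for large $B$ the sum $\sum|\xi|^{2s}|a^B_\xi|^2$ is more than $K^2$ times larger at time $t_*$ than at time $0$. Finally take
\[
a(t)=\lambda a^B(t_*t/T_0),\qquad\lambda^2=\frac{t_*}{T_0N_B}.
\]
This solves the resonant system, and $\|a(0)\|_{\ell^2}^2=O(1/\log B)$.
\end{proof}

\section{The approximation argument}\label{sec:approx}

The following is a standard averaging statement in the Wiener algebra $\mathbb A$ of absolutely convergent Fourier series; compare \cite{CDS}.

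\begin{theorem}\label{thm:approx}
Let $\Lambda$ be a countable complete set, let $a\in C([0,T];\ell^1(\Lambda))$ solve \eqref{reduced}, and let $M=\sum|a_\xi|^2$. Let $\xi_N\in\Z^2$ be the value of $\xi$ when the variables are set equal to $N,N^3,N^9,\dots$, and put
\[
U_N(t,\mathbf x)=e^{-2\im Mt}\sum_{\xi\in\Lambda}a_\xi(t)\,e^{\im\xi_N\cdot\mathbf x-\im|\xi_N|^2t}.
\]
Assume that $U_N(0)$ is smooth, and let $u_N$ be the solution of \eqref{NLS} with this datum. Then $\sup_{[0,T]}\|u_N-U_N\|_{\mathbb A}\to0$ as the integer $N$ tends to infinity.
\end{theorem}

\begin{proof}
Each $\Omega$ has degree at most two in each variable, so its distinct monomials become distinct powers of $N$. Thus $|\Omega_N|\to\infty$ for every triple which is not slow. Insert $U_N$ in the Duhamel formula. The slow triples are accounted for by \eqref{reduced} and by the factor $e^{-2\im Mt}$. So the error is bounded in $\mathbb A$ by
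\[
\sum_{\text{non-slow triples}}\ \sup_{t\leq T}\Big|\int_0^te^{\im\Omega_Nt'}a_{\xi_1}\bar a_{\xi_2}a_{\xi_3}\,dt'\Big| .
\]
This tends to zero by the Riemann--Lebesgue lemma and dominated convergence. The functions $U_N$ are bounded in the algebra $\mathbb A$, on which $e^{\im t\Delta}$ is an isometry. Gronwall's inequality and a continuity argument conclude the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Apply Proposition \ref{prop:word} with $\eps=\delta/4$. Then apply Theorem \ref{thm:toy}, with $\beta$ and the ball $\cB$ small. By \eqref{int1}, along every orbit starting in $\cB$, the cells have total $\ell^2$ norm less than $\delta/4$ at all times, uniformly for $|g|\leq1$.

Take $J$ so large that $\dist(X_m,\omega_g(\cB))<\delta/4$ for $g=(J-\frac32)^{-1/2}$. There are then orbits of the toy model starting in $\cB$, and arbitrarily large times $T$, such that
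\[
\|q(0)-\phi_0\|_{L^2}<\delta/2,\qquad\|q(T)-\phi_1\|_{L^2}<\delta/2 .
\]
Fix one with $\pi/T<\delta^2/16$. By continuity, we may assume that $q(0)$ is smooth.

This orbit gives a solution of \eqref{reduced} on the set $\Lambda$ of Proposition \ref{prop:Lambda}. We give the decoupled mode $\zeta_0$ a mass in $[0,\pi/T]$, chosen so that $e^{-2\im MT}=1$. For large $N$, the finitely many frequencies outside $\Z$ take distinct values. Hence
\[
\sup_{[0,T]}\|U_N(t)-e^{-2\im Mt}q(t)\|_{L^2}
\]
is bounded by a number smaller than $\delta/2$ and independent of $N$. By Theorem \ref{thm:approx}, $u_N$ has the required properties for large $N$.

(2) Let $\Lambda=\Z^2\cup\{\zeta+\rho\xi:\xi\in\Z^2\}$, with the variables ordered as $\Re\zeta,\Im\zeta,\rho$. There are only two centers. By Lemma \ref{lem:centers}, the set $\Lambda$ is complete and \eqref{reduced} splits into two independent systems. Up to phase factors, these are \eqref{NLS} and the resonant system of Section \ref{sec:fast}.

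We take $u_*$ for the first. For the second we take the solution $a$ of Theorem \ref{thm:res}, with mass $M'=\|a\|_{\ell^2}^2$ as small as we wish. Then
\[
U_N(t)=e^{-2\im M't}u_*(t)+e^{-2\im t\|u_*\|_{L^2}^2}\sum_{\xi\in\Z^2}a_\xi(t)\,e^{\im(\zeta+\rho\xi)\cdot\mathbf x-\im|\zeta+\rho\xi|^2t},
\]
where $\zeta=N+\im N^3$ and $\rho=N^9$. For $M'$ small and $N$ large, Theorem \ref{thm:approx} gives $\sup_{[0,T]}\|u_N-u_*\|_{L^2}<\delta$. Since $\zeta/\rho\to0$, we have
\[
\lim_{N\to\infty}\rho^{-2s}\|u_N(0)\|_{H^s}^2=\sum|\xi|^{2s}|a_\xi(0)|^2 .
\]
For each fixed $\xi$, the modulus of the Fourier coefficient of $u_N(T_0)$ at $\zeta+\rho\xi$ tends to $|a_\xi(T_0)|$. By Fatou's lemma,
\[
\liminf_{N\to\infty}\rho^{-2s}\|u_N(T_0)\|_{H^s}^2\geq\sum|\xi|^{2s}|a_\xi(T_0)|^2 .
\]
The growth by the factor $K$ now follows from Theorem \ref{thm:res}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:F}}\label{app}

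Analyticity follows from the exponential decay of $w_*$. Put $x=2\sqrt3\,t$. The phase in \eqref{sep} is odd and has modulus at most $2|t|$, so its cosine is at least $1-x^2/6$. Using
\[
\tfrac12e^{x}\leq\tfrac32+\cosh x\leq\tfrac54(1+\cosh x),
\]
we obtain
\[
\sqrt3\,F(0)\geq\int_0^\infty\frac{1-x^2/6}{\frac32+\cosh x}\,dx\geq\frac45-\frac46>0 .
\]

Define $a>0$ by $\cosh a=\frac32$, and let $C_\pm=\cosh\frac{x\pm a}2$. Then $y=(2C_+C_-)^{-1}$ and $\frac d{dx}\log(C_+/C_-)=y\sinh a$. With $\gamma=\sqrt{3/5}$, Euler's Beta integral gives
\begin{align*}
2e^{2\im t}\,\ol{w_*(t)}^{\,2}&=C_+^{-1+\im\gamma}C_-^{-1-\im\gamma}\\
&=\frac{\sinh\pi\gamma}{\pi\gamma}\int_0^1\frac{\lambda^{-\im\gamma}(1-\lambda)^{\im\gamma}}{(\lambda C_++(1-\lambda)C_-)^2}\,d\lambda .
\end{align*}
The function $\lambda C_++(1-\lambda)C_-$ is a positive multiple of $\cosh\frac{x+\chi}2$, where $\tanh\frac\chi2=(2\lambda-1)\tanh\frac a2$. The map $\lambda\mapsto\chi$ is a diffeomorphism from $[0,1]$ onto $[-a,a]$. Also,
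\[
\int_\R\frac{e^{\im\xi x}}{\cosh^2(x/2)}\,dx=\frac{4\pi\xi}{\sinh\pi\xi}.
\]
Hence, with $\xi=(\omega-2)/(2\sqrt3)$,
\[
F(\omega)=\frac\xi{\sinh\pi\xi}\int_{-a}^ae^{-\im\xi\chi}(a+\chi)^{-\im\gamma}(a-\chi)^{\im\gamma}k(\chi)\,d\chi,
\]
where $k$ is smooth and positive on $[-a,a]$.

For $\psi\in C_c^\infty(\R)$, the standard endpoint expansion \cite[\S2.8]{Erdelyi} reads
\[
\int_0^\infty e^{\im\xi t}t^{\pm\im\gamma}\psi(t)\,dt=\psi(0)\,\Gamma(1\pm\im\gamma)\,(-\im\xi)^{-1\mp\im\gamma}+O(\xi^{-2}),
\]
where $\Gamma$ now denotes Euler's function. Applying it at both endpoints, we get, as $\xi\to\pm\infty$,
\[
e^{\pi|\xi|}F(\omega)=c_\pm e^{\im a\xi}|\xi|^{\im\gamma}+c_\pm'e^{-\im a\xi}|\xi|^{-\im\gamma}+O(|\xi|^{-1}),
\]
with nonzero constants $c_\pm,c'_\pm$. This gives the upper bound. The relative phase of the two terms has derivative $2a+o(1)$. So it lies within $\pi/2$ of $2\pi\Z$ on intervals of fixed length with bounded gaps, and this gives the lower bound. \qed

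\end{document}
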